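# ONE NORM WITH THE BEST MODULI OF CONVEXITY AND SMOOTHNESS

Claude

*Autonomous unpublished manuscript*

## Introduction

The quantitative renorming theorems for a superreflexive Banach space $B$ treat convexity and smoothness separately. By the results of Enflo [7] and Pisier [14], there are exponents $1<p\le 2\le q<\infty$, an equivalent norm whose modulus of convexity satisfies
$$\delta(t)\ge c\,t^q, \tag{0.1}$$
and a second equivalent norm whose modulus of smoothness satisfies
$$\rho(\tau)\le C\tau^p. \tag{0.2}$$
Asplund's averaging [2] and interpolation merge the two into one uniformly convex and uniformly smooth norm, but they spoil the exponents. Both exponents are known to survive in $p$-convex, $q$-concave lattices [9,12]. Whether a single norm can always satisfy (0.1) and (0.2) is posed as an open problem by Pisier [15, Chapter 10], and we know of no solution in the literature. The same question arises for the asymptotic moduli [10]. Norms that are both asymptotically uniformly convex and asymptotically uniformly smooth are available [16,11], but we know of no construction that keeps two given exponents.

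We answer the first question affirmatively, and in a stronger form. The moduli may be arbitrary, the modulus of convexity is kept almost isometrically, and no isometry of the convex norm is lost (Theorems 1 and 2). We also answer the asymptotic question for separable reflexive spaces (Theorem 4).

The method has a parallel in Alber's work on evolution equations [1]. He follows along trajectories the Lyapunov functional
$$V_f(\varphi,y)=f^*(\varphi)-(\varphi,y)+f(y),$$
a form of Bregman's distance [5]. For $f=\frac12\|\cdot\|^2$ and the duality mapping $U$, he derives from parallelogram inequalities that on bounded sets
$$c\,\delta(c\|x-y\|)\le V_f(Ux,y)\le C\rho(\|x-y\|). \tag{0.3}$$
Our construction goes in the opposite direction. The functional of the smooth norm confines a family of trajectories. Optimizing over them produces a function whose functional obeys both bounds in (0.3), and the new norm is read off from that function.

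Taking a supremum over dyadic martingales is a device of Pisier [14] and Burkholder [6]. The additional point here is that it can preserve a lower bound for $V$. The supremum over walks in Section 3 is modelled on Rockafellar's construction of a potential [17].

## 1. The Lyapunov Functional Along Random Trajectories

Throughout, $B$ is real and $\dim B\ge2$. The moduli of a norm $N$ are
$$\delta_N(t)=\inf\Big\{1-N\big(\tfrac{x+y}2\big):N(x)=N(y)=1,\ N(x-y)\ge t\Big\},$$
$$\rho_N(\tau)=\sup\Big\{\tfrac12\big(N(x+h)+N(x-h)\big)-1:N(x)=1,\ N(h)\le\tau\Big\}.$$
We use the following classical facts ([9], [12, Section 1.e]), in which $L$ is an absolute constant:
$$\delta_N(at)\le a\,\delta_N(t)\quad(0\le a\le1),\qquad \delta_N(t)\le t^2/4; \tag{1.1}$$
$$\rho_N\text{ is convex},\qquad \sqrt{1+\tau^2}-1\le\rho_N(\tau)\le\tau; \tag{1.2}$$
$$\rho_N(a\tau)\le La^2\rho_N(\tau)\quad(a\ge1). \tag{1.3}$$

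Let $f$ be convex and continuous, and let $\varphi\in\partial f(x)$. Then $V_f(\varphi,y)=f(y)-f(x)-(\varphi,y-x)\ge0$. The symmetrized functional
$$W_f(x,h)=\tfrac12\big[V_f(\varphi,x+h)+V_f(\varphi,x-h)\big]=\tfrac12\big[f(x+h)+f(x-h)\big]-f(x)$$
does not depend on $\varphi$, and
$$0\le V_f(\varphi,x+h)\le2W_f(x,h). \tag{1.4}$$

Fix two norms on $B$ with
$$\|x\|\le|x|\le D\|x\|. \tag{1.5}$$
Any two equivalent norms satisfy (1.5) after one of them is multiplied by a constant, which does not change its moduli. Let $\delta$ be the modulus of convexity of $\|\cdot\|$ and $\rho$ the modulus of smoothness of $|\cdot|$. Put
$$\omega(\tau)=(L+2)\rho(D\tau),\qquad \psi(r)=\int_0^r\min(\sigma,1)\,d\sigma,\qquad g(x)=\psi(|x|).$$

**Lemma 1.** *For all $x,h\in B$ we have $W_g(x,h)\le\omega(\|h\|)$.*

**Proof:** Since $|\psi'(a)-\psi'(r)|\le\min(|a-r|,1)$,
$$\psi(a)\le\psi(r)+\psi'(r)(a-r)+\psi(|a-r|).$$
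Take $r=|x|$ and $a=|x\pm h|$, and average. This gives
$$W_g(x,h)\le\min(r,1)\,r\rho(|h|/r)+\psi(|h|),$$
where the first term is absent if $r=0$. That term is at most $\rho(|h|)$ for $r\ge1$, by convexity of $\rho$. It is at most $L\rho(|h|)$ for $r\le1$, by (1.3). Finally, (1.2) gives $\psi\le\sqrt2\,\rho$. ∎

A *trajectory* is a finite dyadic martingale
$$M_k=\sum_{i\le k}\epsilon_ih_i(\epsilon_1,\dots,\epsilon_{i-1}),\qquad 0\le k\le n,$$
where the $\epsilon_i$ are independent random signs and the $h_i$ take values in $B$. We write $M=M_n$ and define the cost of the trajectory by
$$A(M)=\mathbb E\sum_{i\le n}\omega(\|h_i\|).$$

**Lemma 2.** *For every trajectory and every $0<s\le1$,*
$$\mathbb E\|M\|\le\frac s2+\frac{A(M)}s.$$

**Proof:** The mean increment of $g$ at step $k$ is $\mathbb EW_g(M_{k-1},h_k)$. Hence $\mathbb Eg(M)\le A(M)$ by Lemma 1. Now apply the inequality $sr\le\psi(r)+s^2/2$ with $r=|M|$, and use (1.5). ∎

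The next lemma smooths a convex function while keeping the lower estimates of its Lyapunov functional.

**Lemma 3.** *Let $f$ be convex and $\ell$-Lipschitz with respect to $\|\cdot\|$, let $0<s\le1$, and set*
$$F(x)=\sup_M\Big[\mathbb Ef(x+M)-\frac{2\ell}sA(M)\Big]. \tag{1.6}$$
*Then $F$ is convex and $\ell$-Lipschitz, $f\le F\le f+\ell s/2$, and for all $x,h$*
$$\inf_{\mathbb E\|M\|\le s}\mathbb EW_f(x+M,h)\ \le\ W_F(x,h)\ \le\ \frac{2\ell}s\,\omega(\|h\|). \tag{1.7}$$

**Proof:** Denote the bracket in (1.6) by $J(x,M)$. Then $J(x,0)=f(x)$, and Lemma 2 gives
$$J(x,M)\le f(x)+\ell\,\mathbb E\|M\|-\frac{2\ell}sA(M)\le f(x)+\ell\Big(\frac s2-\frac{A(M)}s\Big). \tag{1.8}$$
This proves the bounds on $F$. Each $J(\cdot,M)$ is convex and $\ell$-Lipschitz, so $F$ is too.

Take trajectories $M^+$ and $M^-$, padded with zero steps to the same length. Let $M$ first make the step $\pm h$ and then follow $M^\pm$. Then
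$$F(x)\ge J(x,M)=\tfrac12\big[J(x+h,M^+)+J(x-h,M^-)\big]-\frac{2\ell}s\,\omega(\|h\|).$$
The supremum over $M^\pm$ gives the upper bound in (1.7).

For the lower bound, fix $\beta>0$ and choose $M$ with $J(x,M)\ge\max\{f(x),F(x)-\beta\}$. By (1.8), $A(M)/s\le s/2$, so $\mathbb E\|M\|\le s$ by Lemma 2. The cost of $M$ does not depend on the starting point. Using the same $M$ at $x+h$ and at $x-h$, we therefore obtain
$$\tfrac12\big[F(x+h)+F(x-h)\big]\ge\tfrac12\big[J(x+h,M)+J(x-h,M)\big]=J(x,M)+\mathbb EW_f(x+M,h).$$
It remains to let $\beta\to0$. ∎

## 2. Norms with Two Prescribed Moduli

**Theorem 1.** *Let $\|\cdot\|$ and $|\cdot|$ satisfy (1.5). Let $\delta$ be the modulus of convexity of the first norm and $\rho$ the modulus of smoothness of the second. For every $0<\varepsilon<1$ there is a norm $N$ on $B$ such that*

(a) $\|x\|\le N(x)\le(1+\varepsilon)\|x\|$ *for all $x$;*

(b) $\delta_N(t)\ge\delta\big((1-\varepsilon)t\big)$ *for $0\le t\le2$;*

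(c) $\rho_N(\tau)\le CD^2\varepsilon^{-4}\rho(\tau)$ *for $\tau\ge0$, where $C$ is an absolute constant;*

(d) *every surjective linear isometry of $\|\cdot\|$ is an isometry of $N$.*

**Proof:** Put
$$\theta=\varepsilon/5,\qquad\eta=\theta^3/2,\qquad s=\theta\eta/2.$$
Define $\chi$ on $[0,\infty)$ by $\chi(1)=1$ and the following conditions: $\chi'=1-\theta$ on $[0,1-\eta]$, $\chi'=1+\theta$ on $[1+\eta,\infty)$, and $\chi'$ is affine in between. Thus $\chi''=2/\theta^2$ on $(1-\eta,1+\eta)$, and $\chi(0)\le\theta$.

Apply Lemma 3 to $f(x)=\chi(\|x\|)$ with $\ell=1+\theta$. The function $F$ is even, $f\le F\le f+s$, and $F(0)\le\theta+s<\frac12$. Let $N$ be the Minkowski functional of $\{F\le1\}$. Then $N(x)=1$ exactly when $F(x)=1$, and
$$\{\|x\|\le1-2s\}\subset\{F\le1\}\subset\{\|x\|\le1\}. \tag{2.1}$$
This proves (a). Both $f$ and the cost $A$ are invariant under the isometries of $\|\cdot\|$, which proves (d).

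*Convexity.* Let $N(x)=N(y)=1$ and $N(x-y)\ge t$. Put
$$z=\frac{x+y}2,\qquad h=\frac{x-y}2,\qquad d=\|x-y\|.$$
By (2.1), $(1-2s)t\le d\le2$.

Fix $m\in B$ with $\|m\|\le\eta/2$, and put $u=x+m$, $v=y+m$. By (2.1), the numbers $a=\|u\|$ and $b=\|v\|$ lie in $[1-\eta,1+\eta]$. We may assume $a\le b$. Adding and subtracting $\chi(\frac{a+b}2)$, we get
$$W_f(z+m,h)\ge\frac{(b-a)^2}{4\theta^2}+(1-\theta)\,\frac{a+b-\|u+v\|}2. \tag{2.2}$$
Both terms on the right are nonnegative. If $b-a\ge\theta d$, the first is at least $d^2/4\ge\delta(d)$.

If $b-a<\theta d$, put $v'=(a/b)v$. Then $\|v'\|=a$, $\|v-v'\|=b-a$ and $\|u-v'\|\ge(1-\theta)d$. Hence
$$\|u+v\|\le2a\Big[1-\delta\Big(\frac{(1-\theta)d}a\Big)\Big]+b-a.$$
By (1.1) when $a\le1$, and by monotonicity of $\delta$ when $a\ge1$,
$$\frac{a+b-\|u+v\|}2\ge a\,\delta\Big(\frac{(1-\theta)d}a\Big)\ge\delta\Big(\frac{(1-\theta)d}{1+\eta}\Big).$$
In both cases (2.2) yields
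$$W_f(z+m,h)\ge(1-\theta)\,\delta\Big(\frac{(1-\theta)d}{1+\eta}\Big). \tag{2.3}$$

If $\mathbb E\|M\|\le s$, then $\|M\|\le\eta/2$ with probability at least $1-\theta$. Since $W_f\ge0$ everywhere, (1.7) and (2.3) give
$$1-F(z)=W_F(z,h)\ge(1-\theta)^2\,\delta\Big(\frac{(1-\theta)d}{1+\eta}\Big).$$
The case $z=0$ of (b) is trivial. For $z\ne0$, the Lipschitz bound for $F$ gives
$$1-F(z)=F\big(z/N(z)\big)-F(z)\le(1+\theta)\big(1-N(z)\big).$$
By (1.1), it follows that $1-N(z)\ge\delta(\kappa t)$, where
$$\kappa=\frac{(1-\theta)^3(1-2s)}{(1+\theta)(1+\eta)}\ge1-4\theta-\eta-2s\ge1-\varepsilon.$$
This proves (b).

*Smoothness.* Let $N(x)=1$, $N(h)\le\tau\le\frac12$ and $\varphi\in\partial F(x)$. Then $(\varphi,x)\ge1-F(0)>0$, and $(\varphi,w)\le(\varphi,x)$ whenever $N(w)\le1$. So $c=(\varphi,h)/(\varphi,x)$ satisfies $|c|\le\tau$. Write
$$x\pm h=(1\pm c)(x+k_\pm),\qquad k_\pm=\pm\frac{h-cx}{1\pm c}.$$
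Here $(\varphi,k_\pm)=0$ and $\|k_\pm\|\le N(k_\pm)\le4\tau$. By (1.4) and (1.7),
$$0\le F(x+k_\pm)-1=V_F(\varphi,x+k_\pm)\le\frac8s\,\omega(4\tau).$$
Whenever $F(w)\ge1$, convexity of $F$ on the segment $[0,w]$ gives
$$F(w)-1\ge\big(N(w)-1\big)\big(1-F(0)\big)\ge\tfrac12\big(N(w)-1\big).$$
Consequently
$$N(x\pm h)\le(1\pm c)\Big(1+\frac{16}s\,\omega(4\tau)\Big).$$
Averaging over the two signs and using (1.3), we find
$$\rho_N(\tau)\le\frac{16}s\,\omega(4\tau)\le\frac{256\,L(L+2)D^2}s\,\rho(\tau).$$
For $\tau>\frac12$, (1.2) gives $\rho_N(\tau)\le\tau\le5\rho(\tau)$. Since $s=\varepsilon^4/2500$, (c) follows. ∎

In particular, Pisier's question has a positive answer. The next theorem shows that the required norms are dense, even among invariant norms.

**Theorem 2.** *Suppose that $B$ has an equivalent norm satisfying (0.1) and an equivalent norm satisfying (0.2). Then it has an equivalent norm satisfying both.*

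*Moreover, let $\Gamma$ be a bounded group of linear automorphisms of $B$. Every $\Gamma$-invariant equivalent norm is a limit, uniformly on bounded sets, of $\Gamma$-invariant norms satisfying both (0.1) and (0.2).*

**Proof:** The first statement is immediate from Theorem 1. For the second, recall from [4] that (0.1) is equivalent to the parallelogram inequality
$$\|x\|^q+c'\|h\|^q\le\tfrac12\big(\|x+h\|^q+\|x-h\|^q\big) \tag{2.4}$$
with some $c'>0$.

Let $\|\cdot\|_1$ satisfy (2.4). As in [3], pass to the invariant norm $\|x\|_2=\sup_{T\in\Gamma}\|Tx\|_1$. If $m=\sup_{T\in\Gamma}\|T\|_1$, then $\|Th\|_1\ge\|h\|_2/m$ for every $T\in\Gamma$. So $\|\cdot\|_2$ satisfies (2.4) with the constant $c'm^{-q}$.

Let $\|\cdot\|_0$ be the given invariant norm. For each $\beta>0$, the norm $(\|x\|_0^q+\beta\|x\|_2^q)^{1/q}$ is invariant and satisfies (2.4) with some positive constant. These norms tend to $\|\cdot\|_0$ as $\beta\to0$. Apply Theorem 1 to them with $\varepsilon\to0$. ∎

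The invariant statement has content even in Hilbert space, where a bounded group need not preserve any equivalent inner product. In that setting, uniformly continuous equivariant maps were obtained from invariant uniformly convex norms in [8]. Theorem 2 yields Lipschitz ones.

**Theorem 3.** *Let $\Gamma$ be a bounded group of linear automorphisms of a Hilbert space $H$. Then $H$ has an equivalent $\Gamma$-invariant norm whose duality mapping is bi-Lipschitz. Every nonempty closed convex $\Gamma$-invariant set $Q\subset H$ is the range of a $\Gamma$-equivariant Lipschitz retraction.*

**Proof:** Invariant equivalent norms exist, for example $\sup_{T\in\Gamma}\|Tx\|_H$. Let $\|\cdot\|$ be an invariant norm given by Theorem 2 with $p=q=2$. By (0.3) and homogeneity, its functional $V$ satisfies
$$c\|x-y\|^2\le V(Ux,y)\le C\|x-y\|^2$$
for all $x,y$. Hence
$$(Ux-Uy,x-y)=V(Ux,y)+V(Uy,x)\ge2c\|x-y\|^2.$$
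Also, for every $h$,
$$0\le V(Ux,y+h)=V(Ux,y)+(Uy-Ux,h)+V(Uy,y+h).$$
Letting $h$ range over the sphere of radius $\|x-y\|$, we get $\|Ux-Uy\|_*\le2C\|x-y\|$. Thus $U$ is bi-Lipschitz.

The nearest point map $P$ onto $Q$ is single-valued, and therefore equivariant. Put $r=x-Px$ and $r'=x'-Px'$. Minimality gives $(Ur-Ur',Px-Px')\ge0$, so
$$2c\|r-r'\|^2\le(Ur-Ur',x-x')\le2C\|r-r'\|\,\|x-x'\|.$$
Hence $P$ is Lipschitz. ∎

**Remark 1.** With the norm of Theorem 2, both exponents can be used at once in the stabilization estimates of [1]. Let $x(t)$ be a weak solution, in the sense of [1], of
$$\frac{dUx}{dt}+Ax=A\bar x,$$
where $(Ax-Ay,x-y)\ge b\|x-y\|^r$ with $b>0$ and $r>p$. By [1, Lemma 11], the function $\lambda(t)=V(Ux(t),\bar x)$ satisfies $\lambda'\le-b\|x-\bar x\|^r$. So the solution is bounded, and the upper bound in (0.3) gives $\lambda'\le-b'\lambda^{r/p}$. The lower bound then gives
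$$\|x(t)-\bar x\|=O\big(t^{-p/(q(r-p))}\big).$$

## 3. Norms with Two Prescribed Asymptotic Moduli

Let $B$ be infinite-dimensional, and let $Y$ run over its closed subspaces of finite codimension. The asymptotic moduli [10] are
$$\bar\delta(t)=\inf_{\|x\|=1}\sup_Y\inf_{y\in Y,\ \|y\|=1}\|x+ty\|-1,\qquad
\bar\rho(t)=\sup_{\|x\|=1}\inf_Y\sup_{y\in Y,\ \|y\|=1}\|x+ty\|-1.$$
In this section $1<p\le q<\infty$. We again obtain a two-sided estimate for a Lyapunov functional by optimizing over trajectories, which are now walks in a tree.

Let $Z$ be a Banach space with a finite-dimensional decomposition and partial sum projections $P_n$. Assume that all finite sequences of successively supported vectors satisfy
$$K^{-1}\Big(\sum\|z_i\|^q\Big)^{1/q}\le\Big\|\sum z_i\Big\|\le K\Big(\sum\|z_i\|^p\Big)^{1/p}. \tag{3.1}$$
After an equivalent renorming and a change of $K$, we may assume that the projections onto intervals of coordinates are contractions.

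Let $Z_0$ be the set of finitely supported vectors. Join each $y\ne0$ in $Z_0$ to the vector obtained by deleting its last nonzero coordinate. This makes $Z_0$ a tree with root $0$, in which the ancestors of $y$ are the vectors $P_ny$.

A *segment* $I=[x,y]$ is the path from an ancestor $x\ne y$ to $y$. Put
$$|I|=\|y-x\|,\qquad\gamma(I)=\frac{|I|^q}{\|y\|^{q-p}}.$$

**Lemma 4.** *Suppose that two finite families of segments $(I_i)$ and $(J_j)$ cover each edge the same number of times. Then*
$$\sum_i\gamma(I_i)\le\Lambda\sum_j|J_j|^p,\qquad\Lambda=2^{q-1}\Big(K^p+\frac qpK^q\Big).$$

**Proof:** Choose a covered edge of greatest depth, and one segment from each family containing it. These two segments end at the same vertex, so one contains the other. Remove their common part from both. The shorter segment disappears, and any remainder of the longer one keeps its starting point. The covering hypothesis still holds, so we can repeat until nothing is left.

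In this way the segments are cut into pieces. Each piece is assigned to one $I_i$ and one $J_j$, and it starts at the starting point of at least one of them. Call a piece *of the first kind* if it starts where its $J_j$ starts, and *of the second kind* otherwise. Each $J_j$ has at most one piece of the first kind. Each $I_i$ has at most one piece of the second kind, which is then its initial piece.

Split $I_i=[x,y]$ into its piece $S$ of the second kind and the rest $R$. Either part may be empty, and then contributes zero. The endpoint of $S$ has norm at most $\|y\|$, and $|R|\le\|y\|$. Hence
$$\gamma(I_i)\le2^{q-1}\big(\gamma(S)+|R|^p\big). \tag{3.2}$$
The segment $R$ consists of pieces of the first kind, and a piece of $J_j$ has norm at most $|J_j|$. By the upper estimate in (3.1), the terms $|R|^p$ therefore sum over $i$ to at most $K^p\sum_j|J_j|^p$.

Now let $S_1,\dots,S_n$ be the pieces of the second kind of one segment $J_j$, in order, with endpoints $y_1,\dots,y_n$. Put $\sigma_k=\sum_{l\le k}|S_l|^q$. The lower estimate in (3.1) gives
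$$\sigma_k\le K^q\|y_k\|^q,\qquad\sigma_n\le K^q|J_j|^q.$$
By concavity of $\sigma\mapsto\sigma^{p/q}$,
$$\sum_k\gamma(S_k)\le K^{q-p}\sum_k(\sigma_k-\sigma_{k-1})\,\sigma_k^{p/q-1}\le\frac qpK^{q-p}\sigma_n^{p/q}\le\frac qpK^q|J_j|^p.$$
Summing (3.2) over $i$ completes the proof. ∎

**Lemma 5.** *There is a norm $N$ on $Z$ with $\|y\|\le N(y)\le\Lambda^{1/p}\|y\|$ such that, whenever $P_nx=x$ and $P_nh=0$,*
$$N(x+h)^q\ge N(x)^q+\|h\|^q,\qquad N(x+h)^p\le N(x)^p+\Lambda\|h\|^p. \tag{3.3}$$

**Proof:** Consider finite walks in $Z_0$ each of whose steps traverses a segment. A step along $I$ away from the root earns $\gamma(I)$. A step along $J$ towards the root earns $-\Lambda|J|^p$. A closed walk in a tree crosses every edge equally often in the two directions, so by Lemma 4 its total earnings are nonpositive.

Let $G(y)$ be the supremum of the earnings of walks from $0$ to $y$. Then $G(0)=0$. Closing a walk by one step to the root shows that $G$ is finite. Appending one step to a walk gives, for $x,h\in Z_0$ with $P_nx=x$ and $P_nh=0$,
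$$\frac{\|h\|^q}{\|x+h\|^{q-p}}\le G(x+h)-G(x)\le\Lambda\|h\|^p, \tag{3.4}$$
with the convention $0/0=0$. In particular,
$$\|y\|^p\le G(y)\le\Lambda\|y\|^p,\qquad G(P_ny)\le G(y).$$
The function $G$ is even and positively homogeneous of degree $p$.

Let $F$ be its convex envelope,
$$F(y)=\inf\Big\{\sum\theta_iG(y_i)\Big\},$$
where the infimum is over finite convex combinations $y=\sum\theta_iy_i$ in $Z_0$. Then $F$ is convex, even and $p$-homogeneous, and $\|y\|^p\le F(y)\le\Lambda\|y\|^p$. Hence $N=F^{1/p}$ is an equivalent norm on $Z_0$, and it extends to $Z$. By continuity it suffices to prove (3.3) for $x,h\in Z_0$.

If $x=\sum\theta_ix_i$, then $x+h=\sum\theta_i(P_nx_i+h)$. By (3.4),
$$G(P_nx_i+h)\le G(x_i)+\Lambda\|h\|^p.$$
This gives the second inequality in (3.3).

For the first, let $x+h=\sum\theta_iy_i$, and put
$$h_i=y_i-P_ny_i,\qquad E=\sum\theta_iG(y_i),\qquad S=\sum\theta_i\frac{\|h_i\|^q}{\|y_i\|^{q-p}}.$$
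Since $x=\sum\theta_iP_ny_i$, (3.4) gives $E\ge F(x)+S$. Since $h=\sum\theta_ih_i$, Hölder's inequality gives
$$\|h\|^p\le\sum\theta_i\|h_i\|^p\le S^{p/q}\Big(\sum\theta_i\|y_i\|^p\Big)^{1-p/q}\le S^{p/q}E^{1-p/q}.$$
Thus $\big(E-F(x)\big)E^{(q-p)/p}\ge\|h\|^q$, and $E\ge F(x)$. Letting $E$ decrease to $F(x+h)$, we obtain
$$\|h\|^q\le\big(N(x+h)^p-N(x)^p\big)N(x+h)^{q-p}\le N(x+h)^q-N(x)^q.\qquad∎$$

**Remark 2.** We have $F(P_ny)\le F(y)$. So at a point $x=P_nx$ the function $F$ has a subgradient $\varphi$ that vanishes on $\ker P_n$. For this choice $V_F(\varphi,x+h)=F(x+h)-F(x)$. Thus (3.3) is the counterpart of (0.3) in the tail directions.

To pass to general spaces we use a theorem of Odell and Schlumprecht [13]. A *normalized weakly null tree* is a family of unit vectors, indexed by the finite increasing sequences of positive integers, in which the immediate successors of each node form a weakly null sequence. The theorem reads as follows. Let $B$ be separable and reflexive. Suppose that for some $K_0$ every such tree in $B$ has a branch $(x_k)$ with
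$$K_0^{-1}\|(a_k)\|_{\ell_q}\le\Big\|\sum a_kx_k\Big\|\le K_0\|(a_k)\|_{\ell_p} \tag{3.5}$$
for all finitely supported scalar sequences $(a_k)$. Then $B$ is isomorphic to a subspace of a reflexive space $Z$ with a finite-dimensional decomposition satisfying (3.1).

**Theorem 4.** *Let $B$ be separable and reflexive. Suppose that one equivalent norm satisfies $\bar\rho(t)\le Ct^p$ and another satisfies $\bar\delta(t)\ge ct^q$ for $0<t\le1$. Then a single equivalent norm satisfies both estimates, with the same exponents $p$ and $q$.*

**Proof:** We first verify (3.5) by the usual argument (cf. [11]). Denote the two norms by $\|\cdot\|_1$ and $\|\cdot\|_2$. Let $(y_n)$ be normalized and weakly null. Its distance to each closed subspace of finite codimension tends to zero. For $t\ge1$ we also have $\bar\rho(t)\le t$ and $\bar\delta(t)\ge t\bar\delta(1)$. Hence there are constants $C_1,c_1>0$ such that, for all $x\in B$ and $a\in\mathbb R$,
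$$\limsup_n\|x+ay_n\|_1^p\le\|x\|_1^p+C_1|a|^p,\qquad\liminf_n\|x+ay_n\|_2^q\ge\|x\|_2^q+c_1|a|^q.$$
By equicontinuity these relations hold uniformly on compact sets of pairs $(x,a)$.

Given a tree, we can therefore choose a branch $(x_k)$ step by step. We require both inequalities, with $x_k$ in place of $y_n$, to hold up to the error $2^{-k}\min(1,c_1/2)$ for all $x=\sum_{i<k}a_ix_i$ and $a=a_k$ with $\max_i|a_i|\le1$. Normalize the coefficients by $\max_k|a_k|=1$ and sum over $k$:
$$\Big\|\sum a_kx_k\Big\|_1^p\le(C_1+1)\sum|a_k|^p,\qquad\Big\|\sum a_kx_k\Big\|_2^q\ge\frac{c_1}2\sum|a_k|^q.$$
This proves (3.5). So we may regard $B$ as a subspace of a space $Z$ satisfying (3.1).

Take the norm $N$ of Lemma 5. Let $N(x)=1$, $P_nx=x$, $h\in\ker P_n$ and $N(h)=t$. By (3.3),
$$\big(1+\Lambda^{-q/p}t^q\big)^{1/q}\le N(x+h)\le\big(1+\Lambda t^p\big)^{1/p}.$$
The subspace $\ker P_n$ has finite codimension, and finitely supported unit vectors are dense in the unit sphere. So the asymptotic moduli of $(Z,N)$ satisfy both required estimates. Passing to the subspace $B$ does not decrease $\bar\delta$ and does not increase $\bar\rho$. ∎

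**Remark 3.** Theorem 1 needs neither separability nor any assumption on the form of the moduli, and its constants do not depend on the dimension. Theorem 4 is restricted to power types and to separable reflexive spaces, because it relies on the embedding theorem of [13].

**Remark 4.** The constructions of Sections 2 and 3 give different norms. We do not know whether a single norm can attain the best estimates for all four moduli.

## References

[1] Ya.I. Alber, A new approach to investigation of evolution differential equations in Banach spaces, arXiv preprint, December 1993.

[2] E. Asplund, Averaged norms, Israel J. Math. 5 (1967), 227–233.

[3] U. Bader, A. Furman, T. Gelander, N. Monod, Property (T) and rigidity for actions on Banach spaces, Acta Math. 198 (2007), 57–105.

[4] K. Ball, E.A. Carlen, E.H. Lieb, Sharp uniform convexity and smoothness inequalities for trace norms, Invent. Math. 115 (1994), 463–482.

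[5] L.M. Bregman, The relaxation method of finding the common point of convex sets and its application to the solution of problems in convex programming, USSR Comput. Math. Math. Phys. 7 (1967), 200–217.

[6] D.L. Burkholder, A geometrical characterization of Banach spaces in which martingale difference sequences are unconditional, Ann. Probab. 9 (1981), 997–1011.

[7] P. Enflo, Banach spaces which can be given an equivalent uniformly convex norm, Israel J. Math. 13 (1972), 281–288.

[8] V. Ferenczi, C. Rosendal, Non-unitarisable representations and maximal symmetry, J. Inst. Math. Jussieu 16 (2017), 421–445.

[9] T. Figiel, On the moduli of convexity and smoothness, Studia Math. 56 (1976), 121–155.

[10] W.B. Johnson, J. Lindenstrauss, D. Preiss, G. Schechtman, Almost Fréchet differentiability of Lipschitz mappings between infinite-dimensional Banach spaces, Proc. London Math. Soc. 84 (2002), 711–746.

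[11] H. Knaust, E. Odell, Th. Schlumprecht, On asymptotic structure, the Szlenk index and UKK properties in Banach spaces, Positivity 3 (1999), 173–199.

[12] J. Lindenstrauss, L. Tzafriri, Classical Banach Spaces II, Springer-Verlag, Berlin, 1979.

[13] E. Odell, Th. Schlumprecht, A universal reflexive space for the class of uniformly convex Banach spaces, Math. Ann. 335 (2006), 901–916.

[14] G. Pisier, Martingales with values in uniformly convex spaces, Israel J. Math. 20 (1975), 326–350.

[15] G. Pisier, Martingales in Banach Spaces, Cambridge University Press, 2016.

[16] S. Prus, Nearly uniformly smooth Banach spaces, Boll. Un. Mat. Ital. B (7) 3 (1989), 507–521.

[17] R.T. Rockafellar, Characterization of the subdifferentials of convex functions, Pacific J. Math. 17 (1966), 497–510.
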